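\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}

\title{Counting the longest increasing subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The number $N_n$ of longest increasing subsequences of a uniform permutation of $n$ letters is asymptotically log-normal. We prove that there are constants $\kappa,\sigma>0$ for which $(\log N_n-2\kappa\sqrt n)/n^{1/4}$ converges, with all moments, to a centered normal law of variance $\sigma^2$. In particular, $N_n^{1/\sqrt n}$ has a deterministic limit. The main tools are an FKG bound on detours of zero cost and a second-order decorrelation estimate along the optimal path.
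\end{abstract}

\tableofcontents

\section{Introduction}

A large random permutation has an approximately log-normal number of longest increasing subsequences. Their common length has Tracy--Widom fluctuations of order $n^{1/6}$ \cite{BDJ}. The logarithm of their number fluctuates on the larger scale $n^{1/4}$, and its limit is Gaussian.

Let $N_n$ be the number of increasing subsequences of maximal length in a uniform permutation of $\{1,\dots,n\}$. We call $\log N_n$ the {\bf entropy}.

\begin{theorem}\label{t:main}
There are constants $\kappa,\sigma>0$ such that
\[
\frac{\log N_n-2\kappa\sqrt n}{n^{1/4}}\longrightarrow\mathcal N(0,\sigma^2)
\]
in distribution, and all moments converge.
\end{theorem}

The entropy is also concentrated on this scale.

\begin{theorem}\label{t:tail}
There are $c,C>0$ such that, for all $n\ge1$ and $x>0$,
\[
\PP\big(|\log N_n-2\kappa\sqrt n|>xn^{1/4}\big)\le Ce^{-c\sqrt x}.
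\]
\end{theorem}

By Borel--Cantelli, $N_n^{1/\sqrt n}\to e^{2\kappa}$ almost surely in any coupling of the permutations.

The problem of counting longest increasing subsequences goes back to Hammersley \cite{Ham}. Simulations by Krabbe, Schawe and Hartmann \cite{KSH} indicate that the entropy is about $0.35\sqrt n$ and is approximately Gaussian. To our knowledge, even the law of large numbers was open. Subadditivity does not give it, because a longest subsequence is unlikely to pass through a prescribed location. We obtain $\kappa$ and $\sigma$ as limits and do not evaluate them.

We work with a Poisson process $\Pi$ of unit intensity in $\R^2$, whose coordinates we call time and height. For $u=(s,x)\le v=(t,y)$, a {\bf chain} from $u$ to $v$ is an increasing sequence of points of $\Pi$ in $(s,t]\times[x,y)$. Let $L(u,v)$ be the maximal size of such a chain, and let $N(u,v)\ge1$ be the number of chains of that size. Our basic object is
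\begin{equation}\label{e:W}
W(u,v)=\log N(u,v)-\kappa L(u,v).
\end{equation}
Permutations of size $n$ correspond to squares of side $r=\sqrt n$.

\subsection{Ties, resampling and the proof of the main theorem}

Most of the work takes place in a reference model $\PP_r$, defined in Section \ref{s:model}. It has stationary boundary data at times $0$ and $r$, conditioned to have sharp peaks at $(0,0)$ and $(r,r)$. Let $\gamma$ be its top optimal path. Let $W_I$ be the value of \eqref{e:W} between the positions of $\gamma$ at the two ends of a time interval $I$.

A {\bf pivot} is a point used by every optimal path. The count $N$ factors at a pivot. A stretch without pivots contains a detour from $\gamma$ of zero cost. We bound such detours by the method that Agarwal, Sarkar and Vir\'ag \cite{ASV} use for finite-length paths in the directed landscape. An FKG comparison makes nearby detours expensive, and a detour that moves far away creates two distant maxima of a random walk.

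\begin{theorem}[Long ties are unlikely]\label{t:pivot}
Let $I\subset[0,r]$ be an interval of length $h\ge r^{1/10}$. The $\PP_r$-probability that no pivot has its time in $I$ is at most $r^{o(1)}h^{-1/3}$.
\end{theorem}

Hence $W_I$ is nearly additive in $I$. Its increments still have long-range dependence, which the next estimate controls.

\begin{theorem}[Second-order decorrelation]\label{t:mix}
Let $r^{1/3}\le\rho\le d$ and $[s-d,s+d]\subset[0,r]$. If $|G|\le1$ and $G$ depends only on $\Pi$ and $\gamma$ at times in $[0,r]\setminus(s-d,s+d)$, then
\[
\big|\EE_r[W_{[s-\rho,s]}G]\big|\le r^{o(1)}\rho^{1/2}\big((\rho/d)^{2/3}+\rho^{-1/6}\big).
\]
\end{theorem}

It is essential that $2/3>1/2$. Summing the first term over $K$ blocks gives a factor $K^{1/3}$, which is negligible next to $K^{1/2}$. For a general observable the exponent is $1/3$, because the outside influences the local slope of the path. This is why the displacement of the path is superdiffusive. The variable $W$ does not respond to the slope: its law is invariant under $(t,y)\mapsto(t/\lambda,\lambda y)$, and $\kappa$ is chosen to cancel its mean.

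We prove Theorem \ref{t:mix} by resampling the stationary last passage profiles in nested windows around $\gamma(s)$. A change in a window of size $m$ is felt at time distance $d$ only if three walks stay ordered, which has probability at most $r^{o(1)}m/d^{2/3}$.

Both estimates are used with an a priori bound $|W|\le r^{\alpha+o(1)}$, valid for all endpoints. They return a better exponent, but only in probability and only along $\gamma$. A second use of the FKG comparison turns such a bound back into a uniform one. Iteration brings $\alpha$ from $1$ down to $1/2$.

\subsection{Related work}

Duminil-Copin, Kesten, Nazarov, Peres and Sidoravicius \cite{DKNPS} prove an exponential lower bound on the number of maximal paths in lattice last passage percolation with finitely many weight values. Dauvergne and Vir\'ag \cite{DV} show that all longest increasing subsequences share one scaling limit, a geodesic of the directed landscape of \cite{DOV}. That limit does not see their number.

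The closest limit theorem is due to Martin, Sly and Zhang \cite{MSZ}. They prove a law of large numbers for local observables along geodesics in exponential last passage percolation. Like them, we view a geodesic as a second-class particle, following Pimentel \cite{Pim}. Our local law is a discrete version of the Brownian--Bessel picture in \cite{DSV}. The entropy is not a local observable, and its fluctuations require the cancellation in Theorem \ref{t:mix}.

Lemma \ref{l:near} and the division into nearby and far away detours are adapted from \cite[Sections 4 and 5]{ASV}. These build on work of Ganguly and Hammond \cite{GH}. The passage from fixed endpoints to all endpoints, followed by the use of independent time strips, is also modeled on \cite{ASV}.

Comparison with stationary processes is due to Cator and Pimentel \cite{CP}, and is combined with random walk persistence in \cite{BBS}. The nested conditional expectations in Section \ref{s:resample} are in the spirit of the second-order Boltzmann--Gibbs principle \cite{GJ}. The variance lower bound uses a local modification of the kind introduced in \cite{BK}.

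\subsection{Organization of the paper}

Section \ref{s:prelim} states the results we use, and Section \ref{s:model} sets up the reference model. Section \ref{s:ties} treats ties. Section \ref{s:uniform} passes from bounds in probability to uniform tail bounds. Section \ref{s:resample} contains the resampling argument. Section \ref{s:main} runs the iteration, proves the central limit theorem, and ends with the proof that $\sigma>0$.

\section{Notation and preliminaries}\label{s:prelim}

The constants $c,C$ may change from line to line, and $r$ is a large parameter. An event is {\bf overwhelmingly likely} if its complement has probability $O(r^{-D})$ for every $D$. We write $Y\prec Y'$ if $|Y|\le r^\eta Y'$ is overwhelmingly likely for every $\eta>0$, and use the same notation for deterministic quantities. Estimates are uniform over the stated ranges of parameters. The variables we integrate have moments bounded by powers of $r$, so the exceptional events do not affect expectations. Until Section \ref{s:main}, $\kappa\ge0$ is an arbitrary constant.

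\subsection{Chains and their number}

The {\bf trace} of a chain from $(s,x)$ to $(t,y)$ is the function $\pi$ on $[s,t]$ whose value at $t'$ is the height of the first point of the chain after time $t'$. If there is no such point, the value is $y$. We write $\tilde\pi(t')=(t',\pi(t'))$. For $u=(s,x)\le v=(t,y)$, put
\[
\ell(u,v)=\sqrt{(t-s)(y-x)},\qquad \bar L(u,v)=L(u,v)-(t-s)-(y-x).
\]
The {\bf boosts} $(t,y)\mapsto(t/\lambda,\lambda y)$ preserve the law of $\Pi$. Thus the law of $(L,N)(u,v)$ depends only on $\ell(u,v)$.

\begin{lemma}\label{l:cut}
(i) Suppose the rectangle from $u$ to $v$ contains $p$ points, and cut its time interval at $t_1<\dots<t_{K-1}$. There is a longest chain, with trace $\pi$, such that
\[
\Big|W(u,v)-\sum_{i=1}^KW(u_{i-1},u_i)\Big|\le K\log(1+p),
\]
where $u_0=u$, $u_K=v$, and $u_i=\tilde\pi(t_i)$ otherwise.

(ii) In a rectangle of area at most $4r^2$, the maximum of $|W|$ over all subrectangles exceeds $x$ with probability at most $e^{4r-cx}$.
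\end{lemma}
\begin{proof}
For the trace of any longest chain, $L(u,v)=\sum L(u_{i-1},u_i)$ and $N(u,v)\ge\prod N(u_{i-1},u_i)$. There are at most $(1+p)^K$ sequences $(u_i)$, and $N(u,v)$ is at most the sum of their products. This gives (i).

If $\mathcal N$ is the total number of chains in the rectangle, then $N\le\mathcal N$ and $2^L\le\mathcal N$ in every subrectangle. Also $\EE\mathcal N\le\sum_k(2r)^{2k}/k!^2\le e^{4r}$. Markov's inequality gives (ii).
\end{proof}

For $\alpha\in[1/2,1]$, consider the hypothesis
\[
(H_\alpha)\qquad\qquad W((0,0),(r,r))\prec r^\alpha .
\]
Lemma \ref{l:cut}(ii) gives $(H_1)$. Under $(H_\alpha)$,
\begin{equation}\label{e:unif}
W(u,v)\prec1+\ell(u,v)^\alpha\quad\text{simultaneously for all }u\le v\text{ in }[-r^2,r^2]^2.
\end{equation}
For a single pair, this follows by boosting. Given $D$, there is $D'$ such that, outside an event of probability $r^{-D}$, every rectangle has the same Poisson points as a nearby rectangle with corners in $r^{-D'}\mathbb Z^2$. A union bound then gives \eqref{e:unif}.

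\subsection{Last passage estimates}

Let $U_r=\{0\}\times[-r^{2/3},r^{2/3}]$ and $V_r=(r,r)+U_r$. Let $T_r$ be the supremum of $r^{-2/3}|\pi(t)-t|$ over all $t$ and all traces of longest chains from a point of $U_r$ to a point of $V_r$.

\begin{theorem}\label{t:lpp}
For $x>0$ and large $r$, each of the following events has probability at most $Ce^{-cx}$.
\begin{enumerate}
\item[(i)] $|L(u,v)-2\ell(u,v)|>x(1+\ell(u,v))^{1/3}$, for given $u\le v$.
\item[(ii)] $\max|L(u,v)-2\ell(u,v)|>xr^{1/3}$, where the maximum is over $u\in U_r$ and $v\in(0,y)+V_r$, for given $|y|\le r/2$.
\item[(iii)] $T_r>x$, provided $x\le r^{0.3}$.
\end{enumerate}
\end{theorem}

Part (i) is a weak form of the tail bounds in \cite{BDJ,LM,LMR}. Part (ii) follows from \cite[Propositions 10.1 and 10.5]{BSS}. Part (iii) follows from \cite[Theorem 11.1]{BSS} and the ordering of longest chains. The difference between a trace and a linear interpolation is harmless, since consecutive points of a longest chain span an empty rectangle.

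\subsection{The directed landscape}

In this subsection, $(x,t)_r=(tr,tr+2xr^{2/3})$.

\begin{theorem}[\cite{DV}]\label{t:DV}
Along any sequence $r\to\infty$ there is a coupling in which the following holds almost surely. The function $r^{-1/3}\bar L((x,s)_r,(y,t)_r)$ converges locally uniformly on $\{s<t\}$ to the directed landscape $\cL(x,s;y,t)$. Every sequence of longest chains whose rescaled endpoints converge, with distinct limiting times, has a subsequence whose rescaled traces converge uniformly to a geodesic of $\cL$.
\end{theorem}

By \cite{DOV}, the field $\cL(x,0;y,1)+(x-y)^2$ is continuous and stationary. Its marginal is the GUE Tracy--Widom law, which has negative mean. Geodesics between fixed points are almost surely unique.

\begin{theorem}[\cite{BGH,DSV,Bh,Dau}]\label{t:finite}
Fix $\eps\in(0,1/2)$. Almost surely, the geodesics from $[-1,1]$ at time $0$ to $[-1,1]$ at time $1$ have finitely many distinct restrictions to $[\eps,1-\eps]$. Each is a restriction of a geodesic from $(x,\eps/2)$ to $(y,1-\eps/2)$ with $x,y$ rational.
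\end{theorem}

This combines three facts. These geodesics form a compact family \cite{DSV}. Uniformly close geodesics meet \cite[Theorem 1.18]{BGH}. An interior segment of a geodesic is the only geodesic between its endpoints \cite{Bh,Dau}.

\subsection{Hammersley's process}

Let $A(0,\cdot)$ and $-B(r,\cdot)$ be left-continuous counting functions of two rate one Poisson processes on $\R$, independent of each other and of $\Pi$. Extend them to times in $[0,r]$ so that, for $s<t$,
\begin{equation}\label{e:max}
\begin{aligned}
A(t,y)&=\max_{x\le y}\big[A(s,x)+L((s,x),(t,y))\big],\\
B(s,x)&=\max_{y\ge x}\big[L((s,x),(t,y))+B(t,y)\big].
\end{aligned}
\end{equation}
The jumps of $A(t,\cdot)$ and $B(t,\cdot)$ are the {\bf $A$-particles} and {\bf $B$-particles}. The $A$-particles perform Hammersley's process: a point $(t,y)\in\Pi$ pulls the nearest particle above $y$ down to $y$ \cite{AD}. Let $\Pi^A$ be the set of space-time positions from which $A$-particles jump. Define $\Pi^B$ in the same way after a half turn of the plane. Let $L^A,L^B$ be the last passage values in these two point sets.

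\begin{theorem}[Burke's theorem \cite{CG}]\label{t:burke}
Fix $s$. The $A$-particles at time $s$, the $B$-particles at time $s$, the part of $\Pi^A$ before $s$, and the part of $\Pi^B$ after $s$ are independent Poisson processes of unit intensity.
\end{theorem}

Backward in time, a point of $\Pi^A$ pulls up the nearest $A$-particle below it. This is again Hammersley's rule, and similarly for $B$. Therefore
\begin{equation}\label{e:min}
\begin{aligned}
A(t,y)&=\min_{z\ge y}\big[A(s,z)-L^A((t,y),(s,z))\big],&t<s,\\
B(t,y)&=\min_{z\le y}\big[B(s,z)-L^B((s,z),(t,y))\big],&t>s.
\end{aligned}
\end{equation}
The four processes in Theorem \ref{t:burke} thus determine $A$ before $s$ and $B$ after $s$, up to additive constants. They also determine $\Pi$ in the whole strip.

\begin{lemma}[Localization]\label{l:loc}
Let $r^{1/10}\le d\le r$. The following is overwhelmingly likely. In any of the formulas \eqref{e:max}, \eqref{e:min} with $|t-s|\le d$, take a pair of endpoints that is optimal to within $1$, one of which has height in $[-r^2,r^2]$. Then the pair, and the traces of all longest chains joining it, lie within $d^{2/3}\log^3r$ of the line of slope $1$ through either endpoint. If the particles have intensity $\lambda\in[1/2,2]$, the same holds with slope $\lambda^{-2}$.
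\end{lemma}
\begin{proof}
Replace last passage values by $2\ell$ and counting functions by their means. A deviation $w$ from the line then costs at least $c\min(w^2/d,w)$. By Theorem \ref{t:lpp}(i), Poisson tail bounds and a union bound, the errors made in this replacement are at most $C(d^{1/3}+\sqrt w)\log^2(r+w)$. They are smaller than the cost once $w\ge\frac14d^{2/3}\log^3r$. Boosting gives the last claim.
\end{proof}

\section{A stationary model with peaked boundary data}\label{s:model}

We need a model in which Burke's theorem is available and whose optimal paths have nearly fixed endpoints. Let $\Lambda=r^{2/3}\log^4r$, and set
\begin{align*}
a(z)&=r^{-1/3}\big[A(0,zr^{2/3})-A(0,0)-zr^{2/3}\big],\\
b(z)&=r^{-1/3}\big[B(r,r+zr^{2/3})-B(r,r)+zr^{2/3}\big].
\end{align*}
Let $\cK$ be the event that
\[
a(z),\,b(z)\le-H-\sqrt{|z|}\qquad\text{for }1/H\le|z|\le2\log^4r.
\]
For fixed $H\ge1$, we have $\PP(\cK)\ge c_H(\log r)^{-C}$. To see this, require in addition that $a(2^j)\le-H-2^{1+j/2}$ for each dyadic scale $2^j\ge1$. By Donsker's theorem, the first scale costs a factor depending on $H$, and each later scale costs a constant factor. Negative $z$ and the function $b$ are treated in the same way.

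We can therefore fix $H=H_r\to\infty$ so slowly that $1/\PP(\cK)\prec1$. The {\bf reference model} is $\PP_r=\PP(\,\cdot\mid\cK)$. Overwhelmingly likely events remain so under $\PP_r$, and $\Pi$ remains a Poisson process independent of the boundary data.

An {\bf optimal path} is a chain from $(0,x)$ to $(r,y)$ that maximizes the sum of its size and $A(0,x)+B(r,y)$, subject to $|x|,|y-r|\le2\Lambda$. For a given chain we take the largest optimal $x$ and $y$. Exchanging pieces at crossings shows that there are top and bottom optimal traces. The top one is $\gamma$. A point that belongs to both the top and the bottom path is a pivot. For $I=[t,t']$, write
\[
W_I=W(\tilde\gamma(t),\tilde\gamma(t')).
\]
Let $\cO_I$ be the $\sigma$-field generated by $\Pi$ and $\gamma$ at times in $[0,t]\cup[t',r]$.

\begin{lemma}\label{l:model}
With $\PP_r$-probability tending to one, all optimal paths have endpoints within $r^{2/3}/H$ of $(0,0)$ and $(r,r)$. Moreover, the following is overwhelmingly likely under $\PP_r$. For every $t$, the value at $t$ of every optimal trace maximizes $(A+B)(t,\cdot)$ on $[t-\Lambda,t+\Lambda]$ and lies within $\Lambda/4$ of $t$. The largest maximizer is $\gamma(t)$.
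\end{lemma}
\begin{proof}
Measure the offsets $x,y$ of the endpoints in units of $r^{2/3}$, and $\bar L$ in units of $r^{1/3}$. We are then maximizing $a(x)+\bar L(x,y)+b(y)$. By Theorem \ref{t:lpp}(ii) and a union bound over unit intervals,
\[
Z=\sup_{x,y}\Big(\bar L(x,y)-\tfrac12\sqrt{|x|}-\tfrac12\sqrt{|y|}\Big)+\sup_{|x|,|y|\le1}|\bar L(x,y)|
\]
has an exponential tail, uniformly in $r$. Suppose an optimal endpoint has offset $|x|\ge1/H$. Moving all such endpoints to $0$ shows that $H+\frac12\sqrt{|x|}\le Z+1$. This proves the first claim. It also shows that the endpoints are overwhelmingly likely to be within $\Lambda/8$ of the diagonal.

For $|z-t|\le\Lambda$, Lemma \ref{l:loc} shows that the restriction on the endpoints does not affect $A(t,z)$ or $B(t,z)$. So $(A+B)(t,z)$ is the best value among paths routed through $(t,z)$. Such a path has trace at least $z$ at time $t$. This identifies the maximizers, and Lemma \ref{l:loc} gives the bound $\Lambda/4$.
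\end{proof}

Now fix $s$ and work under $\PP$. Let $x_0$ be the largest maximizer of $(A+B)(s,\cdot)$ on $[s-\Lambda,s+\Lambda]$. Let $\cC$ be the event that this window contains at least $\Lambda/2$ particles on each side of $x_0$. It is overwhelmingly likely under $\PP_r$. On $\cC$, the point $x_0$ is a $B$-particle.

List the particles of both types as $\cdots<x_{-1}<x_0<x_1<\cdots$. Let $R_i$ be the depth of $A+B$ below its maximum just above $x_i$. Let $R_i'$ be one plus the depth just below $x_{-i}$. Given the numbers of particles on the two sides of $x_0$ in the window, $R$ and $R'$ are independent simple random walks from $1$, conditioned to stay positive for those numbers of steps. The positions of the particles are uniform order statistics, independent of the walks.

Add $\one_{(x_0,\infty)}$ to $A(s,\cdot)$ and to $B(s,\cdot)$, and apply \eqref{e:min}. This adds an $A$-particle and removes a $B$-particle. Hammersley's rule preserves a single discrepancy. Hence the result at time $t$ is $A(t,\cdot)$ or $B(t,\cdot)$, plus $\one_{(\gamma^s(t),\infty)}$ for some path $\gamma^s$. This path is the {\bf second-class particle} from $(s,x_0)$.

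Backward in time, $\gamma^s$ moves when the jump of an $A$-particle straddles it. It then drops to the point of $\Pi$ that caused the jump, and the value of $A$ along it drops by one. So its past is the trace of a chain that attains the first maximum in \eqref{e:max}. Forward in time, $\gamma^s$ sits on a $B$-particle until that particle moves, and then passes to the next $B$-particle above.

\begin{lemma}\label{l:second}
Under $\PP_r$, it is overwhelmingly likely that $\gamma^s=\gamma$ on $[0,r]$.
\end{lemma}
\begin{proof}
We work on the event in Lemma \ref{l:model}. Let $(t,y)\in\Pi$. As time increases through $t$, an $A$-particle moves from some $y_A>y$ to $y$, and a $B$-particle moves from $y$ to some $y_B<y$. Put $F=A(t-,\cdot)+B(t,\cdot)$. Then $A+B$ changes from $F+\one_{(y_B,y]}$ to $F+\one_{(y,y_A]}$.

The function $F$ is nondecreasing on $(y_B,y]$, continuous at $y$, and nonincreasing on $(y,y_A]$. It jumps up at $y_A$. So the largest maximizer changes only if it lies in $(y_B,y_A]$. In that case it moves from $y$ to the first $B$-particle above $y$, which is below $y_A$. This agrees with both rules for $\gamma^s$.
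\end{proof}

\section{Long ties are unlikely}\label{s:ties}

In this section we prove Theorem \ref{t:pivot} and deduce that $W_I$ is nearly additive.

\subsection{Nearby detours}

The next lemma is a Poisson version of the main step in \cite[Proposition 5.4]{ASV}.

\begin{lemma}[Nearby detours are expensive]\label{l:near}
There are $\theta,c,\tau_0>0$ with the following property. Let $\tau\ge\tau_0$ and $t_i=t_0+i\tau\in[0,r]$ for $0\le i\le q$. With $\PP_r$-probability at least $1-e^{-cq}$, we have
\[
\bar L(\tilde\pi(t_0),\tilde\pi(t_q))\le-cq\tau^{1/3}
\]
for the trace $\pi$ of every longest chain, with any endpoints, that shares no point with the top path during $[t_0,t_q]$ and satisfies $|\pi(t_i)-\gamma(t_i)|\le\theta\tau^{2/3}$ for all $i$.
\end{lemma}
\begin{proof}
Fix the boundary data and a candidate $\Gamma$ for the top path, with trace $g$. Let $Y_i$ be the maximum of $\tau^{-1/3}\bar L$ between the vertical segments of radius $\theta\tau^{2/3}$ around $\tilde g(t_{i-1})$ and $\tilde g(t_i)$, computed without the points of $\Gamma$. If $\Gamma$ is the top path, the left side of the claim is at most $\tau^{1/3}\sum Y_i$.

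The event that $\Gamma$ is the top optimal path in $\Pi\cup\Gamma$ is decreasing in $\Pi$, while $\sum Y_i$ is increasing. We apply the Mecke formula to $\Gamma$, and then the Harris--FKG inequality for Poisson processes \cite{LP}. It thus suffices to bound $\PP(\sum Y_i>-cq)$ for an unconditioned Poisson process, uniformly over deterministic $g$.

The $Y_i$ are now independent. They have uniformly exponential upper tails by Theorem \ref{t:lpp}(ii). For slopes outside $[1/2,3/2]$, use part (i) and monotonicity of $L$ instead.

Consider any sequence of such variables with $\tau\to\infty$. If $\tau^{-2/3}|g(t_i)-g(t_{i-1})-\tau|\to\infty$, the same bounds give $Y_i\to-\infty$ in probability. Otherwise, by Theorem \ref{t:DV} and stationarity, every limit is stochastically dominated by
\[
\max_{|x|,|y|\le\theta}\big(\cL(x,0;y,1)+(x-y)^2\big).
\]
This has negative mean for small $\theta$. So there are $M,\tau_0$ such that $\EE[Y_i\vee(-M)]\le-c$ whenever $\tau\ge\tau_0$. A Chernoff bound finishes the proof.
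\end{proof}

\subsection{Pivots and additivity}

\begin{proof}[Proof of Theorem \ref{t:pivot}]
Fix a small $\eta>0$. Divide $I$ into $q=\lceil r^\eta\rceil$ intervals of length $\tau$. If there is no pivot, the bottom path shares no point with the top path during $I$. Let $\pi$ be its trace. By Lemma \ref{l:loc} and Theorem \ref{t:lpp}(i), it is overwhelmingly likely that
\[
\bar L(\tilde\pi(t_0),\tilde\pi(t_q))\ge-h^{1/3}\log^7r>-cq\tau^{1/3}.
\]
By Lemma \ref{l:near}, we may thus assume that at some time $t_i$ there are two maximizers of $A+B$ at distance at least $m=\theta\tau^{2/3}$. The particles have total intensity two. So we may also assume that $R'_j=1$ for some $j\ge m$ at that time.

For a walk conditioned to stay positive for $p$ steps, this event has probability at most
\[
C\sqrt p\sum_{m\le j\le p}j^{-3/2}(p-j+1)^{-1/2}\le Cm^{-1/2}.
\]
Sum over $i$ and divide by $\PP(\cK)$. The result is $\prec q^{4/3}h^{-1/3}$, and $\eta$ is arbitrary.
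\end{proof}

\begin{corollary}[Near additivity]\label{c:add}
Assume $(H_\alpha)$. Let $t_0<\dots<t_K$ in $[0,r]$ have gaps at least $\rho\ge r^{1/3}$, and let $h=t_K-t_0$. Set
\[
\Delta=\max_\pi\Big|W(\tilde\pi(t_0),\tilde\pi(t_K))-\sum_{i=1}^KW_{[t_{i-1},t_i]}\Big|,
\]
where $\pi$ ranges over the optimal traces. Then $\Delta\prec Kh^\alpha$ and $\EE_r\Delta\prec K^2\rho^{-1/6}h^\alpha$.
\end{corollary}
\begin{proof}
The first bound follows from \eqref{e:unif} and Lemma \ref{l:loc}. Outside an event of probability $\prec K\rho^{-1/6}$, each interval $[t_{i-1},t_i]$ contains a pivot within $\sqrt\rho$ of each of its ends.

A longest chain between two points $u,v$ of an optimal trace can be spliced into that optimal path. It therefore contains every pivot $p$ in between, and
\[
W(u,v)=W(u,p)+W(p,v)-\kappa.
\]
Split all terms of $\Delta$ at the chosen pivots. The long pieces cancel. There remain $O(K)$ pieces of duration at most $2\sqrt\rho$, each of which is $\prec\rho^{\alpha/2}\le\rho^{-1/6}h^\alpha$.
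\end{proof}

\section{Bounds that are uniform in the endpoints}\label{s:uniform}

Our next aim is to recover $(H_\alpha)$ from a bound in probability in the reference model. We first show that finitely many reference models account for the middle parts of all longest chains. A {\bf copy} of the reference model is its image under a translation and a boost, built from the same $\Pi$ and independent boundary data.

\begin{proposition}[Covering]\label{p:cover}
Fix $\eps\in(0,1/4)$ and $\delta>0$. There is a finite family of copies on the time interval $[\eps r/4,r-\eps r/4]$, whose rescaled peak locations do not depend on $r$, with the following property. For large $r$, with probability at least $1-\delta$, the trace of every longest chain from $U_r$ to $V_r$ agrees at both times $\eps r$ and $r-\eps r$ with an optimal trace of one of the copies.

If the endpoints are restricted to lie within $r^{1/2}$ of $(0,0)$ and $(r,r)$, then the single model $\PP_r$ has this property.
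\end{proposition}
\begin{proof}
By Theorem \ref{t:finite}, choose finitely many rational pairs at times $\eps/4$ and $1-\eps/4$ such that, with probability $1-\delta/4$, their geodesics give all the restrictions to $[\eps/2,1-\eps/2]$. Take one copy for each pair. By Lemma \ref{l:model} and Theorem \ref{t:DV}, its top path converges to the geodesic of that pair.

The subsequence statement in Theorem \ref{t:DV} now has the following consequence. For every $\theta'>0$ and large $r$, with probability at least $1-\delta/2$, each trace $\pi$ in question is within $\theta'r^{2/3}$ of one of these top traces throughout $[\eps r/2,r-\eps r/2]$.

Apply Lemma \ref{l:near} in every copy, on $[\eps r/2,\eps r]$ and on $[r-\eps r,r-\eps r/2]$, with a fixed $q$. By Theorem \ref{t:lpp}(ii) and (iii), the infimum of $r^{-1/3}\bar L$ along all our traces over these intervals is tight. This remains true in the coordinates of each copy, since its boost parameter is $1+O(r^{-1/3})$. The lemma would bound this quantity above by $-c_\eps q^{2/3}$.

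Choose $q$ large and then $\theta'$ small. Outside a further event of probability $\delta/2$, each chain shares a point with its nearby top path in both intervals. Splicing the chain into the top path between these points gives the required optimal path.

For the last claim, the argument is the same. All the chains, and $\gamma$, converge to the unique geodesic from $(0,0)$ to $(0,1)$.
\end{proof}

Let $X_r=\max\{|W(u,v)|:u\in U_r,\ v\in V_r,\ u\le v\}$.

\begin{proposition}[From tightness to tails]\label{p:tails}
Let $\alpha\in[1/2,1]$. Suppose that, for all fixed $0<t<t'<1$, the variables $r^{-\alpha}\max_\pi|W(\tilde\pi(tr),\tilde\pi(t'r))|$ are tight under $\PP_r$ as $r\to\infty$, where $\pi$ ranges over the optimal traces. Then there is $M\ge1$ such that
\begin{equation}\label{e:orlicz}
\EE\exp\sqrt{X_r/(Mr^\alpha)}\le2\qquad\text{for all }r\ge1.
\end{equation}
In particular, $(H_\alpha)$ holds.
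\end{proposition}
\begin{proof}
Write $\xi=\sqrt{X_r/(Mr^\alpha)}$. We find $r_0,M_0$ such that, for $r\ge r_0$ and $M\ge M_0$, the bound at all scales in $[1,0.9r]$ implies the bound at $r$. Lemma \ref{l:cut}(ii) starts the induction once $M$ is large enough.

Fix $\eps\le1/2$ and a time strip of length $h=\eps r$. For $1\le i\le r^{0.3}$, let $Y(i)$ be the maximum of $|W(u,v)|$ over $u,v$ on the two sides of the strip and within $ir^{2/3}$ of the diagonal. Cut both sides into segments of length $h^{2/3}$. For large $r$, a translation and a boost map each pair of segments into $U_{h'},V_{h'}$ for some $1\le h'\le1.01h$. The induction hypothesis gives
\begin{equation}\label{e:strip}
\EE\exp\sqrt{Y(i)/(M(1.01h)^\alpha)}\le Ci^2\eps^{-4/3}.
\end{equation}

We first prove a tail bound with a constant independent of $M$. Cut at time $r/2$. On $\{T_r\le i\}$, Lemma \ref{l:cut}(i) gives $X_r\le Y_1(i)+Y_2(i)+C\log r$, apart from an event of probability $e^{-cr^2}$. The variables $Y_1(i),Y_2(i)$ are independent. Since $0.505^{-1/4}>1.18$, we get
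\[
\PP(\xi>x+1)\le Ci^4e^{-1.18x}+Ce^{-ci}+e^{-cr^2}.
\]
For $1\le x\le r^{0.29}$, take $i$ to be a large multiple of $x$. For larger $x$, Lemma \ref{l:cut}(ii) gives the bound $\exp(4r-cx^2\sqrt r)\le e^{-2x}$. Hence
\begin{equation}\label{e:ui}
\PP(\xi>x)\le Ce^{-1.1x}\qquad\text{for all }x>0.
\end{equation}

Next we show that $\xi$ is small in probability. Fix $\delta>0$ and choose $i$ with $\PP(T_r>i)\le\delta$. Cut at $\eps r$ and $r-\eps r$. By Lemma \ref{l:cut}(i) and Proposition \ref{p:cover}, with probability at least $1-3\delta$,
\[
X_r\le Y'(i)+Y''(i)+Z+C\log r.
\]
Here $Y',Y''$ belong to the two end strips. The variable $Z$ is the largest middle contribution among the optimal traces of the finitely many copies.

By \eqref{e:strip}, $\sqrt{(Y'+Y'')/(Mr^\alpha)}\le C\eps^{1/4}\log(i/(\eps\delta))$ with probability at least $1-\delta$. Choose $\eps$ so that this is below $\delta$. By assumption $Z/r^\alpha$ is tight, and it does not depend on $M$. Thus $\PP(\xi>2\delta)\le5\delta$ for large $r$ and $M$. For small enough $\delta$, this and \eqref{e:ui} give $\EE e^\xi\le2$.
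\end{proof}

\section{Resampling near the optimal path}\label{s:resample}

Fix a time $s$. We use the four independent processes of Theorem \ref{t:burke} and the notation $x_i,R_i,R_i',\cC$ of Section \ref{s:model}. The first two subsections work under the unconditioned measure $\PP$.

\subsection{The local law}

Let $\QQ_\lambda$ be the following law on particle configurations. We have $x_0=0$, and the gaps are independent exponentials of rate $2\lambda$. Independently, $R$ and $R'$ are simple random walks from $1$ conditioned to stay positive forever. Thus a positive path of $k$ steps that ends at $i$ has probability $2^{-k}i$.

Let $\Xi_k$ record $x_i-x_0$ for $|i|\le k$, and $R_i,R_i'$ for $i\le k$. Let $\cH_m$ be generated by the numbers of particles on the two sides of $x_0$ in the window, by $x_i,x_{-i},R_i,R_i'$ for $i\ge m$, and by the particles outside the window. These $\sigma$-fields decrease with $m$ and contain $\cC$. Put $\lambda_m=m/(x_m-x_{-m})$.

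\begin{lemma}\label{l:local}
Let $k\ge r^{1/10}$ and $2k\le m\le r^{2/3}$. On $\cC$, we have $\lambda_m-1\prec m^{-1/2}$. The total variation distance between the law of $\Xi_k$ given $\cH_m$ and its law under $\QQ_{\lambda_m}$ is $\prec k/m+k^{-1/2}$.
\end{lemma}
\begin{proof}
The first claim follows from Poisson tail bounds and a union bound over the window. So do the bounds $R_m\prec\sqrt m$ and $R_k\prec\sqrt k$. By Markov's inequality, the last bound also holds conditionally on $\cH_m$, on an overwhelmingly likely event.

Given $\cH_m$, the gaps and the two walks are independent. The $2m$ central gaps are uniform on a simplex. By \cite{DF}, any $2k$ of them are within $Ck/m$ in total variation of independent exponentials with the same mean.

Given $R_m=j$, the density of $(R_1,\dots,R_k)$ with respect to $\QQ_\lambda$ is proportional to
\[
\frac{P_{m-k}(j-i)-P_{m-k}(j+i)}{i},\qquad i=R_k,
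\]
where $P_l$ is the $l$-step kernel of simple random walk. Fix a small $\eta$. We may assume $i\le r^\eta\sqrt k$, $j\le r^\eta\sqrt m$ and $r^{4\eta}k\le m$. With $l=m-k$, the local limit theorem gives the numerator as
\[
\sqrt{\frac2{\pi l}}\;e^{-(i^2+j^2)/2l}\Big(2\sinh\frac{ij}l+O(r^{4\eta}/l)\Big).
\]
So the density is a constant times $1+O(r^{4\eta}(k/m+1/i))$. Finally, $\QQ_\lambda[1/R_k]\le Ck^{-1/2}$. The walk $R'$ is treated in the same way.
\end{proof}

\subsection{Local changes are forgotten}

Let $r^{1/3}\le d$ and $[s-d,s+d]\subset[0,r]$. Let $\cS_m$ be the event that some $z$ with $|z-x_0|\le m$ is optimal to within $1$ in \eqref{e:min}, for some $y$ and for $t=s-d$ or $t=s+d$.

\begin{lemma}\label{l:survive}
For $m\ge1$, we have $\PP(\cS_m\cap\cC)\prec m/d^{2/3}$.
\end{lemma}
\begin{proof}
We treat $t=s-d$. The other case is the same after a half turn. Put $\mu=d^{-1/3}\log^4r$ and $T=\mu^{-2}$. We may assume $m\le T$.

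Let $A'$ solve the first equation of \eqref{e:max} with $L^A$ in place of $L$, starting at time $s-d$ from independent Poisson particles of intensity $1-\mu$. Its particles at time $s$ are Poisson of intensity $1-\mu$. By Theorem \ref{t:burke}, they are independent of the $A$- and $B$-particles at time $s$. From now on we omit the time $s$ from the notation.

Suppose $u=(s-d,y)$ and $z$ realize $\cS_m$, and let $z\le z'\le x_0+T$. By Lemma \ref{l:loc} and the choice of $\mu$, we may assume that the maximum defining $A'(z')$ is attained at a point $u'$ below $u$. Crossing of chains gives
\begin{align*}
A'(z')-A'(z)&\le L^A(u',z')-L^A(u',z)\\
&\le L^A(u,z')-L^A(u,z)\le A(z')-A(z)+1.
\end{align*}
The oscillation of $A-A'$ on $[x_0-m,x_0+m]$ is $\prec\sqrt m$. Fix a small $\eta$ and put $g=\lceil r^\eta\sqrt m\rceil$. Let $Y_1(w),Y_2(w),Y_3(w)$ count the $B$-, $A$- and $A'$-particles in $(x_0,x_0+w]$. Apart from a negligible event, we have
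\begin{equation}\label{e:three}
Y_1(w)+1>Y_2(w)>Y_3(w)-g\qquad\text{for }0\le w\le T.
\end{equation}
The first inequality says that $x_0$ is the largest maximizer. On $\cC$, we may assume that it continues to hold up to $w=\Lambda/5$, and that $A+B\le(A+B)(x_0)$ on $[x_0-\Lambda/5,x_0]$.

By the Mecke formula for the $B$-particle at $x_0$, it is enough to bound the probability of these conditions at a deterministic $x_0$ and multiply by $2\Lambda$. The $Y_i$ are then independent Poisson processes. Since $\mu^2T=1$, changing the rate of $Y_3$ to one on $[0,T]$ has density $\prec1$.

For equal rates, the product of the three pairwise differences of the walks in \eqref{e:three} is a martingale. It starts below $Cg^2$ and vanishes at the first collision. Stop it when both gaps are at least $T^{1/2-\eta}$. In each interval of length $T^{1-2\eta}$, stopping or a collision occurs with conditional probability at least $c$. Optional stopping therefore bounds the probability of \eqref{e:three} by
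\[
Cg^2T^{-3/2+3\eta}+\exp(-cT^{2\eta}).
\]

At $w=T$ the first gap is $\prec\sqrt T$. Keeping it positive up to $\Lambda/5$ costs a further factor $\prec\sqrt{T/\Lambda}$. The independent condition below $x_0$ costs $C\Lambda^{-1/2}$. The total is
\[
\prec\Lambda\cdot g^2T^{-3/2+3\eta}\cdot\sqrt{T/\Lambda}\cdot\Lambda^{-1/2}=g^2T^{-1+3\eta}.
\]
As $\eta$ is arbitrary, the claim follows.
\end{proof}

\subsection{The decorrelation estimate}

Extend $\QQ_\lambda$ by placing its particles at time $0$ and adding an independent unit Poisson process $\Pi^A$ at negative times. Then \eqref{e:min} defines $A$, $\Pi$ and $\gamma^0$ at negative times. Set
\[
w_\rho=W(\tilde\gamma^0(-\rho),\tilde\gamma^0(0)),\qquad e_j(\rho)=\QQ_1\big[w_\rho^j\,;\,|w_\rho|\le\rho^2\big],\quad j=1,2.
\]
The boost with parameter $\lambda$ maps $\QQ_\lambda$ to $\QQ_1$ and leaves $W$ unchanged. Hence
\begin{equation}\label{e:boost}
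w_\rho\text{ under }\QQ_\lambda\text{ has the law of }w_{\rho/\lambda}\text{ under }\QQ_1.
\end{equation}

\begin{proposition}\label{p:mix}
Assume $(H_\alpha)$. Let $r^{1/3}\le\rho\le d$ and $[s-d,s+d]\subset[0,r]$. Let $G$ be $\cO_{[s-d,s+d]}$-measurable with $|G|\le1$. Then, for $J=[s-\rho,s]$ and $j=1,2$,
\begin{align}
\EE_r\big[(W_J^j-e_j(\rho))G\big]&\prec\rho^{j\alpha}\big((\rho/d)^{1/3}+\rho^{-1/3}\big),\label{e:first}\\
\EE_r[W_JG]&\prec\rho^\alpha\big((\rho/d)^{2/3}+\rho^{-1/3}\big)+\sup_{\rho/2\le\rho'\le2\rho}|e_1(\rho')|.\label{e:second}
\end{align}
\end{proposition}
\begin{proof}
Fix a small $\eta>0$, and put $k=\lceil r^\eta\rho^{2/3}\rceil$ and $F=(r^\eta\rho^\alpha)^j$.

\emph{Step 1: localization.} Let
\[
D=\{(t,y):t\in J,\ |y-x_0-(t-s)|\le k/4\},
\]
and define $D'$ in the same way with $k/8$. On $\cC$, the following statements are overwhelmingly likely, by Lemma \ref{l:loc} and \eqref{e:unif}.

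The particles $x_{-k},\dots,x_k$ include all those within $k/4$ of $x_0$. For points of $D'$, the minima in \eqref{e:min} are attained by chains and endpoints in $D$, both with and without the extra particle. They determine $\Pi\cap D'$. They also determine $\gamma^s$ on $J$, since this path stays in $D'$. All longest chains from $\tilde\gamma^s(s-\rho)$ to $\tilde\gamma^s(s)$ lie in $D'$, and the corresponding $|W|$ is at most $r^\eta\rho^\alpha$.

So there is a function $f$ of $\Xi_k$ and the recentered set $\Pi^A\cap D$, with $|f|\le F$, that is overwhelmingly likely to equal $W(\tilde\gamma^s(s-\rho),\tilde\gamma^s(s))^j$.

The same $f$ works under $\QQ_1$. Indeed, the first $r^3$ particles on each side have density at most $Cr^6$ with respect to Poisson particles. The remaining particles are overwhelmingly unlikely to affect the minima, since $[0,z]$ contains at least $z/2$ of the $A$-particles for all $z\ge r^2$. By boosting, $f$ also works under $\QQ_\lambda$ when $|\lambda-1|\le\rho^{-1/3}$. For such $\lambda$, \eqref{e:boost} gives
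\begin{equation}\label{e:Qf}
\QQ_\lambda f=e_j(\rho/\lambda)+O(r^{-10}).
\end{equation}
In particular, $e_j(\rho)\prec\rho^{j\alpha}$. We may assume $4k\le d^{2/3}$. Otherwise both claims hold trivially, up to a factor $r^{C\eta}$.

\emph{Step 2: removing the conditioning.} Let $G^*$ be $\one_{\cK\cap\cC}$ times $G$, evaluated with $\gamma^s$ in place of $\gamma$. By Lemma \ref{l:second} and $1/\PP(\cK)\prec1$, it suffices to bound $\EE[(f-e)G^*]$. Here $e=e_j(\rho)$ for \eqref{e:first}, and $e=0$ for \eqref{e:second}. On $\cC$, the variable $G^*$ is a function of the increments of $A$ before $s-d$, those of $B$ after $s+d$, and $\gamma^s$ at these times.

\emph{Step 3: resampling $\Pi^A$.} Resample $\Pi^A\cap D$. Suppose a minimizing chain from time $s-d$, with or without the extra particle, uses a point of $D$. By Lemma \ref{l:loc}, it ends within $k$ of $x_0$. So if $\cS_k$ fails in both samples, the minima at time $s-d$ agree and $G^*$ is unchanged. The new $G^*$ is conditionally independent of $f$ given the particles. With $f_k=\EE[f\mid\Xi_k]-e$, Lemma \ref{l:survive} gives
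\[
\EE[(f-e)G^*]-\EE[f_kG^*]\prec Fk/d^{2/3}.
\]

\emph{Step 4: resampling the particles.} Let $m$ run through $2k,4k,\dots,m_*$, where $d^{2/3}/2<m_*\le d^{2/3}$. Put $f_m=\EE[f_k\mid\cH_m]$. Resample the particles conditionally on $\cH_m$, keep $\Pi^A$ and $\Pi^B$, and let $G_m^*$ be the new value of $G^*$. Conditional independence gives $\EE[(f_{m/2}-f_m)G_m^*]=0$.

The resampling preserves the number of particles of each type in $[x_{-m},x_m]$. Outside this interval it therefore leaves $A(s,\cdot)$, $B(s,\cdot)$ and $\one_{(x_0,\infty)}$ unchanged. The interval is overwhelmingly likely to lie within $m$ of $x_0$ in both samples. In that case, \eqref{e:min} shows that $G^*_m=G^*$ unless $\cS_m$ occurs in one of the samples.

Consequently, if $\phi_m$ are deterministic bounds with $f_m\prec\phi_m$ on $\cC$, telescoping and Lemma \ref{l:survive} give
\begin{equation}\label{e:tele}
\EE[f_kG^*]\prec\phi_{m_*}+\sum_m(\phi_{m/2}+\phi_m)\frac m{d^{2/3}}.
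\end{equation}

It is overwhelmingly likely that $|\lambda_m-1|\le\rho^{-1/3}$. For \eqref{e:second}, Lemma \ref{l:local} and \eqref{e:Qf} allow
\[
\phi_m=F(k/m+k^{-1/2})+\sup_{\rho/2\le\rho'\le2\rho}|e_1(\rho')|.
\]
For \eqref{e:first}, we also use that the laws of $\Xi_k$ under $\QQ_\lambda$ and $\QQ_1$ are within $C\sqrt k\,|\lambda-1|$ in total variation. This allows $\phi_m=F(\sqrt{k/m}+k^{-1/2})$. Both choices are trivially valid at $m=k$. Substitute them in \eqref{e:tele}, which has $O(\log r)$ terms, and recall that $\eta$ is arbitrary.
\end{proof}

\section{Proof of the main theorem}\label{s:main}

\subsection{The growth constant}

We use an elementary fact twice. Let $e$ be locally bounded and $0<\beta<1$. Suppose that $|e(\rho_1+\rho_2)-e(\rho_1)-e(\rho_2)|\le C\rho^\beta$ for all large $\rho$ and all $\rho_1,\rho_2\in[\rho,2\rho]$. Then
\begin{equation}\label{e:linear}
e(\rho)=c_0\rho+O(\rho^\beta)\quad\text{for some }c_0\in\R.
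\end{equation}
Indeed, $\varphi(\rho)=\lim_i2^{-i}e(2^i\rho)$ exists and is within $O(\rho^\beta)$ of $e(\rho)$. It is bounded and midpoint affine on each $[\rho,2\rho]$, and $\varphi(2\rho)=2\varphi(\rho)$. Hence it is linear.

Assume $(H_\alpha)$. Take $r=\rho^2$ and two adjacent intervals of lengths $\rho_1,\rho_2\in[\rho,2\rho]$ that meet at $r/2$. Apply \eqref{e:first} with $G=1$ and $d=r/4$ to each of them and to their union. Corollary \ref{c:add} then gives
\begin{equation}\label{e:meanadd}
e_1(\rho_1+\rho_2)-e_1(\rho_1)-e_1(\rho_2)\prec\rho^{\alpha-1/6}.
\end{equation}

First use this with $\alpha=1$ and with the constant in \eqref{e:W} set to zero. By \eqref{e:linear}, the mean entropy per unit time under $\QQ_1$ converges to a finite nonnegative limit. {\bf We define $2\kappa$ to be this limit}, and use this $\kappa$ in \eqref{e:W} from now on.

Under $\QQ_1$, we have $L(\tilde\gamma^0(-\rho),\tilde\gamma^0(0))-2\rho\prec\rho^{2/3}$. This follows from Lemma \ref{l:loc}, Theorem \ref{t:lpp}(i) and the density bound in Step 1 above. So now $e_1(\rho)=o(\rho)$. By \eqref{e:linear} and \eqref{e:meanadd},
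\begin{equation}\label{e:mean}
(H_\alpha)\quad\Longrightarrow\quad|e_1(\rho)|\le\rho^{\alpha-1/6+o(1)}.
\end{equation}

\subsection{The fluctuation exponent}

The next lemma says that $W_I$ is nearly centered given everything outside $I$, with no gap in time.

\begin{lemma}\label{l:block}
Assume $(H_\alpha)$. Let $I\subset[0,r]$ have length $h\ge\sqrt r$. If $G$ is $\cO_I$-measurable and $|G|\le1$, then $\EE_r[W_IG]\prec h^{\alpha-1/120}$.
\end{lemma}
\begin{proof}
Split $I$ into $K=\lceil h^{1/20}\rceil$ blocks of length $\rho$. For $i<K$, apply \eqref{e:second} and \eqref{e:mean} to the $i$th block, with $d=\rho\min(i,K-i)$. The last block contributes $\prec\rho^\alpha$. Summing and using Corollary \ref{c:add}, we get
\[
\EE_r[W_IG]\prec\rho^\alpha K^{1/3}+K^2\rho^{-1/6}h^\alpha.
\]
The first term equals $h^\alpha K^{1/3-\alpha}\le h^\alpha K^{-1/6}$. The second is smaller.
\end{proof}

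\begin{proposition}\label{p:half}
The hypothesis $(H_{1/2})$ holds.
\end{proposition}
\begin{proof}
Assume $(H_\alpha)$ with $\alpha>1/2$, and fix $0<t<t'<1$. Split $[tr,t'r]$ into $K=\lceil r^{1/500}\rceil$ intervals $I_i$ of length $h$. Each $W_{I_i}$ is $\prec h^\alpha$ and is $\cO_{I_l}$-measurable for $l\ne i$. By Lemma \ref{l:block},
\[
\EE_r\Big(\sum_iW_{I_i}\Big)^2\prec Kh^{2\alpha}+K^2h^{2\alpha-1/120}\prec r^{2\alpha'},\qquad\alpha'=\alpha-\frac{\alpha-1/2}{500}.
\]
The error in Corollary \ref{c:add} has mean $\prec K^2h^{-1/6}r^\alpha=o(r^{\alpha'})$. So Proposition \ref{p:tails} applies with every exponent above $\alpha'$, and $(H_{\alpha'})$ holds. Starting from $\alpha=1$, the iterates decrease to $1/2$. By the definition of $\prec$, this gives $(H_{1/2})$.
\end{proof}

Theorem \ref{t:mix} now follows from \eqref{e:second} and \eqref{e:mean}.

\subsection{The Gaussian limit}

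Repeat the argument for \eqref{e:meanadd} with $j=2$ and $\alpha=1/2$. Lemma \ref{l:block} bounds the cross term, so
\[
e_2(\rho_1+\rho_2)-e_2(\rho_1)-e_2(\rho_2)\prec\rho^{1-1/120}.
\]
By \eqref{e:linear}, the limit $\sigma^2=\lim_{\rho\to\infty}e_2(\rho)/\rho$ exists and is finite.

\begin{proposition}\label{p:clt}
Fix $0<t<t'<1$. Under $\PP_r$, for any measurable choice of an optimal trace $\pi$, the variable $r^{-1/2}W(\tilde\pi(tr),\tilde\pi(t'r))$ converges in distribution to $\mathcal N(0,\sigma^2(t'-t))$.
\end{proposition}
\begin{proof}
Take $K$, $h$ and $I_i$ as in the last proof. Put $Z_i=W_{I_i}/\sqrt r$ and $Z=\sum Z_i$. By Corollary \ref{c:add}, it suffices to treat $Z$. Note that $Z_i\prec K^{-1/2}$.

Let $g(z)=e^{\mathrm i\omega z}$, with $\omega$ in a compact set. Taylor's formula gives
\[
\EE_r[Zg(Z)]=\sum_i\EE_r[Z_ig(Z-Z_i)]+\sum_i\EE_r[Z_i^2g'(Z)]+o(1).
\]
By Lemma \ref{l:block}, the first sum is $\prec K^{1/2}h^{-1/120}$, so it tends to zero.

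In the second sum, discard the indices within $2K^{1/4}$ of either end. For each remaining $i$, remove from $Z$ the blocks within $2K^{1/4}$ of $i$. The total error is $\prec K^{-1/4}$. Now apply \eqref{e:first} with $j=2$, $\rho=h$ and $d=K^{1/4}h$. It replaces each $Z_i^2$ by $e_2(h)/r$, at a total cost $\prec K^{-1/12}$. Restoring the removed terms, we obtain
\[
\EE_r[Zg(Z)]=\sigma^2(t'-t)\,\EE_r[g'(Z)]+o(1).
\]
So the characteristic function $\psi$ of $Z$ satisfies $\psi'(\omega)=-\sigma^2(t'-t)\omega\psi(\omega)+o(1)$, locally uniformly. Since $\psi(0)=1$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:tail}, apart from positivity]
Proposition \ref{p:clt} verifies the assumption of Proposition \ref{p:tails} with $\alpha=1/2$. Thus \eqref{e:orlicz} and \eqref{e:strip} hold with this exponent.

Let $r=\sqrt n$. Let $y_n$ be the height of the $(n+1)$st lowest point of $\Pi$ in $(0,r]\times[0,\infty)$, and put $v=(r,y_n)$. The $n$ points below it form a uniform permutation, so we may take $N_n=N(0,v)$. The variable $ry_n$ has the Gamma law with shape $n+1$. In particular, $v\in V_r$ outside an event of probability $Ce^{-cr^{4/3}}$. When $v\in V_r$,
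\[
|\log N_n-2\kappa r|\le X_r+\kappa|L(0,v)-2\ell(0,v)|+2\kappa|y_n-r|.
\]
Theorem \ref{t:tail} follows from \eqref{e:orlicz}, Theorem \ref{t:lpp}(ii) and the Gamma tail. The exceptional event is harmless, since $N_n\le2^n$ leaves only $x\le Cr^{3/2}$ to consider.

Next, fix $\delta>0$ and cut at $\eps r$ and $r-\eps r$ by Lemma \ref{l:cut}(i). By Theorem \ref{t:lpp}(iii) and \eqref{e:strip}, with probability at least $1-\delta$ the two end pieces contribute at most $C_\delta\sqrt{\eps r}\log^2(1/\eps)$. By the last claim of Proposition \ref{p:cover}, with probability tending to one the middle piece is that of an optimal trace under $\PP_r$. Apply Proposition \ref{p:clt}, then let $\eps\to0$ and $\delta\to0$. This gives
\[
W(0,v)/\sqrt r\longrightarrow\mathcal N(0,\sigma^2).
\]
Since $L(0,v)-2r\prec r^{1/3}$, this is the convergence in Theorem \ref{t:main}. The moments converge by Theorem \ref{t:tail}.
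\end{proof}

The same proof with $v=(r,r)$ gives
\begin{equation}\label{e:var}
\operatorname{Var}\log N((0,0),(r,r))=\sigma^2r+o(r).
\end{equation}

\subsection{Variance lower bound}

It remains to show that the limit is not degenerate.

\begin{proposition}
We have $\sigma>0$ and $\kappa>0$.
\end{proposition}
\begin{proof}
Consider the cells of the grid $\zeta\mathbb Z^2$ inside $[0,r]^2$, where $\zeta$ is a small constant. Divide each cell into $5\times5$ subcells. Call a cell a {\bf gadget} if it has exactly one point in each of the subcells $(1,1),(2,4),(4,2),(5,5)$, at most one point in $(3,3)$, and no other points. Denote these points by $p^-,q_1,q_2,p^+$ and $q_3$, respectively. A gadget is {\bf active} if every longest chain of the square contains $p^-$ and $p^+$.

Suppose we add $q_3$ to an active gadget that lacks it. Every point that precedes $q_3$ precedes $q_1$ or $q_2$, and the same is true for points that follow $q_3$. Both $q_1$ and $q_2$ lie on longest chains, in the same position. So the maximal length does not change.

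Now take a longest chain through $q_3$. Its initial part can be continued through $q_1$ or $q_2$ to a longest chain of the old configuration. It must therefore end at $p^-$. Likewise, its final part begins at $p^+$.

Hence adding or deleting $q_3$ in an active gadget changes $N$ by exactly the factor $3/2$ or $2/3$, and does not change the set of active gadgets. Condition on the configuration obtained by deleting $q_3$ from all active gadgets. The presences of these points are then independent Bernoulli variables, with a parameter in $(0,1)$ that depends only on $\zeta$. Thus
\[
\operatorname{Var}\log N((0,0),(r,r))\ge c_\zeta\,\EE\,\#\{\text{active gadgets}\}.
\]

Call a cell $Q$ {\bf open} if some longest chain of $\Pi\setminus Q$ in the square has all its points southwest or northeast of $Q$. This event is independent of $\Pi\cap Q$. An open gadget is active, because a chain can collect three points in $Q$ only by using $p^-$ and $p^+$. It is therefore enough to show that the expected number of open cells is at least $cr$.

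Call a step between consecutive points of a chain short if one of its two increments is at most $2\zeta$. Suppose that at least half the steps of an $l$-point chain are short. Then at least $j=\lceil(l-1)/4\rceil$ of them are short in the same coordinate. The expected number of such chains is at most
\[
2^{l+1}\,\frac{r^l}{l!}\,\frac{(2\zeta)^jr^{l-j}}{(l-j)!}\le2^{l+1}e^{2r}(2\zeta)^j.
\]
For small $\zeta$, the sum over $l\ge r$ tends to zero. So with probability tending to one, a longest chain has at least $r/3$ steps that are not short. The rectangle spanned by each such step contains a cell, and that cell is open. By \eqref{e:var}, $\sigma>0$.

Finally, $\log N_n\ge0$. If $\kappa$ were zero, the limit in Theorem \ref{t:main} would be nonnegative, which is impossible for $\sigma>0$.
\end{proof}

\end{document}
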